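# Finite solution sets of word equations and expressible languages

Claude

*Autonomous unpublished manuscript*

## Abstract

In 1977, Makanin proved that the solvability of word equations is decidable. How long the solutions must be is still not understood. Plandowski and Rytter conjectured that a solvable equation of length $n$ has a solution of length $2^{\mathrm{poly}(n)}$. To our knowledge, the best published bound is doubly exponential, even for equations with a unique solution.

We prove a singly exponential bound for every unknown that takes only finitely many values. It follows from a pumping theorem, which has two consequences.

- If an equation of length $n$ has finitely many solutions, then all of them have length $2^{O(n^4)}$. This proves the Plandowski–Rytter conjecture for such equations, and is optimal up to the polynomial in the exponent.
- The set of values of one unknown, called an *expressible language*, satisfies a pumping lemma with threshold $2^{O(n^4)}$. If this language is finite, each of its words has a straight-line program of size $\mathrm{poly}(n)$, even when the equation has infinitely many solutions.

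The conjecture for arbitrary equations is not settled here.

## 1 Introduction

### 1.1 The length of solutions of word equations

A *word equation* is a pair $U=V$ of words over constants and unknowns. Its *length* is $n=|UV|$. A *solution* is a morphism $h$ that fixes the constants, maps the unknowns to words of constants, and satisfies $h(U)=h(V)$.

Makanin [Mak77] showed that solvability is decidable. Plandowski and Rytter [PR98] showed that it can be verified in nondeterministic time $\mathrm{poly}(n,\log N)$, where $N$ is the length of a shortest solution. Their conjectured bound $N\le 2^{\mathrm{poly}(n)}$ would therefore make the problem NP-complete. Plandowski proved a doubly exponential bound [Pla99] and membership in PSPACE [Pla04].

Exponential length is unavoidable. The equation
$$X_k\,a\,X_k\,b\,X_{k-1}\,b\cdots b\,X_1=a\,X_k\,X_{k-1}^2\,b\cdots b\,X_1^2\,b\,a$$
has the unique solution $X_i=a^{2^{i-1}}$ (cf. [KP96]).

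The most direct way to refute the conjecture would be an equation of this kind whose unique solution is much longer. The known descriptions of all solutions by finite graphs [Pla06, Jeż16] do not exclude this. These graphs have exponential size, and a path in them may multiply the length at every step.

### 1.2 Expressible languages

A language $\mathcal L$ is *expressed* by an unknown $X$ of an equation if $\mathcal L=\{h(X): h\text{ is a solution}\}$. These are exactly the languages definable by existential formulas over a free monoid [KMP00].

The question above has a stronger form in this setting: how long can the words of a finite expressible language be? Here the other unknowns may take infinitely many values. So it is not enough to turn a long solution into infinitely many solutions. The new solutions must differ at $X$.

### 1.3 Our results

**Definition 1.1.** A solution $h$ *pumps at $X$* if there are a nonempty word $c$ and, for each unknown $Y$, a factorization $h(Y)=y_0y_1\cdots y_{r(Y)}$ into possibly empty factors, such that $r(X)\ge1$ and
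$$h_t(Y)=y_0\,c^t\,y_1\,c^t\cdots c^t\,y_{r(Y)}$$
defines a solution for every $t\ge0$.

**Theorem 1.2.** There is an absolute constant $C$ with the following property. Let $h$ be a solution of a word equation of length $n$, and let $\mathcal S$ be a set of its unknowns. If $|h(X)|>2^{Cn^4}$ for some $X\in\mathcal S$, then some solution that agrees with $h$ on $\mathcal S$ pumps at an unknown of $\mathcal S$.

The solution $h$ need not contain any high power to begin with. We draw two consequences, whose proofs follow that of the theorem in Section 5.3.

**Corollary 1.3.** If an equation of length $n$ has finitely many solutions, then each has length $2^{O(n^4)}$, and their number is $2^{O(n^5)}$. There is a nondeterministic polynomial-time algorithm that accepts every solvable equation with finitely many solutions and accepts no unsolvable equation.

**Corollary 1.4.** Let $\mathcal L$ be expressed by an equation of length $n$.

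1. Every $u\in\mathcal L$ with $|u|>2^{Cn^4}$ has a factorization $u=y_0\cdots y_r$, with $r\ge 1$, such that $y_0c^ty_1\cdots c^ty_r\in\mathcal L$ for some nonempty $c$ and all $t\geq 0$.
2. If $\mathcal L$ is finite, then each of its words has length at most $2^{Cn^4}$ and a straight-line program of size $\mathrm{poly}(n)$.

By (1), the lengths in an infinite expressible language contain an infinite arithmetic progression, and its words contain arbitrarily high powers. By (2), equations with auxiliary unknowns are only polynomially more succinct than straight-line programs as descriptions of a single word.

### 1.4 More previous works

*Periodicity.* Bulitko [Bul70] and Kościelski and Pacholski [KP96] showed that the exponents of the powers in a solution are governed by a small linear system. We use their method to dispose of high powers. Our work concerns the opposite case, in which the solution has none. Whether infinitely many solutions force high powers is discussed in [PS19]. Our concern is the singly exponential threshold and the control of a prescribed unknown.

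*Band complexes.* Viewing a solution as a family of identifications between intervals goes back to Makanin, and underlies the Rips machine [BF95, GLP94]. Our insertions are combinatorial Dehn twists, and the two cases in Section 5 resemble the thin and surface cases of that theory. We do not run the machine. Instead we use minimal polynomial bases, in the sense of Kronecker and Forney [For75], to locate one scale at which the identifications almost form a forest.

*Inexpressibility.* Karhumäki, Mignosi and Plandowski [KMP00] proved inexpressibility results by finding, in a word with many distinct factors, a part that can be replaced freely. The fact that otherwise every factor crosses a cut is due to [PR98]. Corollary 1.4 needs no hypothesis on the number of factors.

*Organization.* Section 2 introduces the gap graph of a solution. Section 3 describes its cycles. Section 4 contracts it to a graph with few cycles. Section 5 finds a pump in that graph and proves the stated results. Appendix A proves the periodicity bound.

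## 2 Preliminaries

### 2.1 Notation

Assume $n\ge2$. For a solution $h$, put $W=h(U)=h(V)$. A *gap* is an integer $g$ with $0\le g\le |W|$, thought of as the place after the $g$th letter of $W$. A *cut* is a gap $|h(P)|$, where $P$ is a prefix of $U$ or of $V$. There are at most $n$ cuts. Any other gap lies strictly inside exactly one occurrence of an unknown on each side of the equation.

Graphs may have loops and parallel edges. Edges are oriented, but paths and connectivity ignore the orientation. For a function $m$ on the vertices, its *defect* on an edge is its value at the source minus its value at the target.

### 2.2 The exponent of periodicity

Put $B=2^{8n}$. The next lemma is a relative form of the bound in [KP96], and is proved in Appendix A.

**Lemma 2.1.** Let $h$ minimize $|h(U)|$ among the solutions with given values on $\mathcal S$. If $h$ pumps at no unknown of $\mathcal S$, then $W$ has no factor $u^B$ with $u$ nonempty.

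In Sections 4, 5.1 and 5.2 we assume that $W$ has no such factor. We use this only through the following fact.

**Fact 2.2.** If two gaps at distance $\delta>0$ are followed by the same $j$ letters, or preceded by the same $j$ letters, then $\delta>j/B$.

Indeed, $W$ then has a factor of length $j+\delta$ with period $\delta$.

### 2.3 The gap graph

Fix one occurrence of each unknown $Y$. Every other occurrence of $Y$ gives a *band* $\beta$ of *width* $w_\beta=|h(Y)|$. Let $a_\beta$ and $a'_\beta$ be the gaps at which the fixed and the other occurrence start. There are fewer than $n$ bands.

The *gap graph* $G$ has the gaps as vertices. For each band $\beta$ and each *index* $i$ with $1\le i<w_\beta$, it has an edge $(\beta,i)$ from $a_\beta+i$ to $a'_\beta+i$. The ends of this edge are preceded by the same $i$ letters and followed by the same $w_\beta-i$ letters.

**Lemma 2.3.** Let $m$ be a nonnegative integer function on the gaps that vanishes at the cuts, and let $c$ be a nonempty word. Suppose that in every band either all defects vanish, or there are indices $i<i'$ such that:

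- the defects at $i$ and $i'$ sum to zero, and all other defects vanish;
- the word between $a_\beta+i$ and $a_\beta+i'$ is $c$;
- $m(a_\beta+j)=0$ for $i<j<i'$.

If $m$ is positive at a gap inside the fixed occurrence of $X$, then $h$ pumps at $X$.

*Proof.* Insert $c^{t\,m(g)}$ into $W$ at every gap $g$. Nothing is inserted at a cut, so it suffices to show that the two sides of each band remain equal. This is clear away from $i$ and $i'$. The factor $c$ between them becomes $c^{tx}\,c\,c^{ty}$ on one side and $c^{tx'}\,c\,c^{ty'}$ on the other, with $x+y=x'+y'$. ∎

## 3 Cycles of the gap graph

Let $Z$ be the cycle space of $G$ over $\mathbb C$. A *simple cycle* is the signed indicator vector of a closed path without repeated vertices or edges. To *shift* a cycle is to add the same integer to the indices of all its edges.

For $z\neq0$, let $\lambda(z)$ be the minimum of $i-1$, and $\rho(z)$ the minimum of $w_\beta-1-i$, over the edges $(\beta,i)$ of $z$. The *width* $\omega(z)=\lambda(z)+\rho(z)+1$ is the number of shifts of $z$ that stay inside the bands.

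The dimension of $Z$ may be huge, but up to shifts it has few generators.

**Lemma 3.1.** There are simple cycles $z_1,\dots,z_r$, with $r<n$ and $\lambda(z_j)=0$, such that $Z$ is spanned by the shifts of the $z_j$ by $0,1,\dots,\omega(z_j)-1$.

*Proof.* Identify the edge $(\beta,i)$ with $\xi^{i-1}$ times the $\beta$th unit vector. Consider the polynomial vectors $z=(z_\beta)$ satisfying
$$\sum_\beta(\xi^{a'_\beta}-\xi^{a_\beta})\,z_\beta=0.\tag{3.1}$$
The definitions of $\lambda,\rho,\omega$ extend to them, and $Z$ consists of those with $\deg z_\beta\le w_\beta-2$ for all $\beta$. Shifting is multiplication by a power of $\xi$.

Choose $z_j$ to be a simple cycle of maximum width outside the $\mathbb C(\xi)$-span of $z_1,\dots,z_{j-1}$, as long as one exists. Shift it so that $\lambda(z_j)=0$. Then $r<n$, and the widths $\omega_j=\omega(z_j)$ are nonincreasing. We observe:

(∗) A solution $y$ of (3.1) with $\omega(y)>\omega_j$ lies in the $\mathbb C(\xi)$-span of $z_1,\dots,z_{j-1}$.

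Indeed, a shift of $y$ lies in $Z$. It is a combination of simple cycles contained in its support, and each of these has width at least $\omega(y)$.

Now write any $z\in Z$ as $\sum p_jz_j$ with $p_j\in\mathbb C(\xi)$. We show that each $p_j$ is a polynomial of degree less than $\omega_j$.

Suppose some $p_j$ has a pole at $\theta\in\mathbb C$. The terms of highest pole order give a nontrivial relation $\sum\alpha_jz_j(\theta)=0$. Let $J$ be the largest index with $\alpha_J\ne0$. Then $(\xi-\theta)^{-1}\sum\alpha_jz_j$ solves (3.1) and has $\lambda\ge0$ and $\rho\ge\omega_J$. This contradicts (∗).

Suppose next that $e=\max_j(\deg p_j-\omega_j+1)$ is positive. Let $\alpha_j$ be the coefficient of $\xi^{\omega_j-1+e}$ in $p_j$, and define $J$ as before. The coefficient of $\xi^{w_\beta-2+e}$ in the $\beta$th entry of $z$ vanishes for every $\beta$. Hence $\sum\alpha_j\xi^{\omega_j-1}z_j$ has $\rho\ge1$. It also has $\lambda\ge\omega_J-1$, which again contradicts (∗). ∎

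## 4 Contraction at a suitable scale

### 4.1 Choosing the scale

Put $D=4nB$ and $K=BD^{2n+1}$. For a positive integer $s$, define
$$\delta_0=100n^2s,\quad L=100nB\delta_0,\quad \mu=2BL,\quad \ell=400n^2K\mu,\quad M=B\ell .$$
The ratio $\Lambda=M/s$ depends only on $n$, and $\Lambda=2^{O(n^2)}$.

Call the following numbers *special*:

- the widths $w_\beta$ and $\omega_j$;
- for each $z_j$ and each band $\beta$ it uses, the least index $o_{j\beta}$ of an edge of $z_j$ in $\beta$;
- likewise, the least value of $w_\beta-i$ over the edges $(\beta,i)$ of the rightmost shift of $z_j$.

There are at most $3n^2$ special numbers. So we can choose $s\in\{1,\Lambda,\dots,\Lambda^{3n^2}\}$ such that none lies in $(s,M]$. Fix this $s$, and assume from now on that $X$ is an unknown with
$$|h(X)|>\Lambda^{3n^2+1}\ge M.\tag{4.1}$$

A band or a cycle $z_j$ is *narrow* if its width is at most $s$, and *wide* otherwise. A wide cycle uses only wide bands.

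In a wide band, the edges with $i\le\ell$ form its *left zone*, those with $w_\beta-i\le\ell$ form its *right zone*, and the rest are *inner*. There are at most $2n$ zones.

A *class* is a connected component of the graph formed by all gaps and the inner edges. Distinct gaps of one class are followed by the same $\ell$ letters. By Fact 2.2,
$$\text{a class contains at most } B \text{ of any } \ell \text{ consecutive gaps.}\tag{4.2}$$

### 4.2 Heights

We describe how wide cycles meet the left zones. Right zones are treated by reversing all words.

Let $z_j$ be wide. Its vertices are all followed by the same $\omega_j$ letters, so two of its edges in one band are more than $\omega_j/B>\ell$ apart. Hence its edges in left zones are exactly the edges $(\beta,o_{j\beta})$ with $o_{j\beta}\le s$. Let $N_j$ be the set of these left zones.

For $0\le x\le\ell$, the shift of $z_j$ by $x$ meets no right zone, and its vertices are all followed by the same $\ell$ letters.

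Join each wide $j$ to the zones in $N_j$. The zones in one component of this bipartite graph form a *cluster*.

**Lemma 4.1.** There are integers $o_\beta$ with $|o_\beta|\le ns$ such that, for each wide $j$, the difference $o_{j\beta}-o_\beta$ is the same for all $\beta\in N_j$.

*Proof.* Consider a cycle $\beta_0,j_1,\beta_1,\dots,j_p,\beta_p=\beta_0$ of the bipartite graph, so $p\le n$. Put
$$i_0=(n+1)s,\qquad i_q=i_{q-1}+o_{j_q\beta_q}-o_{j_q\beta_{q-1}}.$$
All $i_q$ lie in $[s,(2n+1)s]$. So $(\beta_{q-1},i_{q-1})$ and $(\beta_q,i_q)$ lie on one shift of $z_{j_q}$ by an amount in $[0,\ell]$.

It follows that $a_{\beta_0}+i_0$ and $a_{\beta_0}+i_p$ are followed by the same $\ell$ letters. Since $|i_p-i_0|\le ns<\ell/B$, Fact 2.2 gives $i_p=i_0$. We may therefore set $o_\beta=0$ for one zone of each cluster and propagate along the bipartite graph. ∎

The *height* of the left-zone edge $(\beta,i)$ is $i-o_\beta$. Heights and clusters of right zones are defined symmetrically. A height, or a zone edge of that height, is *regular* if the height lies in $[(n+1)s,\ \ell-ns]$. Each zone has one edge of every regular height, and at most $3ns$ other edges.

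For each wide $j$, the signs of its left-zone edges form a vector indexed by the zones. Its rightmost shift gives a second vector, on the right zones. Each vector is supported in one cluster. Let $\mathcal V$ be their span. The construction gives the following.

**Fact 4.2.** Let $k$ be a regular height.

1. For each of these vectors $v$, some shift of a wide cycle consists of inner edges and of zone edges of height $k$, the latter with coefficients $v$.
2. The coefficients of any shift of a wide cycle on the edges of height $k$ form a vector in $\mathcal V$.
3. The word between two given regular heights is the same in all zones of a cluster.

### 4.3 The contracted graph

Choose a maximal set of zones that supports no nonzero vector of $\mathcal V$, and call these zones *kept*. Let $Q$ be the graph whose vertices are the classes and whose edges are the regular edges of the kept zones. By (4.2), its degrees are at most $D$.

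A vertex is *hot* if it contains a gap strictly inside the fixed occurrence of $X$. By (4.1) and (4.2), there are at least $\ell/B$ hot vertices.

**Lemma 4.3.** Deleting at most $ns$ edges turns $Q$ into a forest.

*Proof.* Let $Z_0\le Z$ consist of the cycles supported on inner edges and edges of $Q$. Restriction maps $Z_0$ onto the cycle space of $Q$.

By Lemma 3.1, the span $Z_1$ of the shifts of wide cycles has codimension at most $ns$ in $Z$. For $z\in Z_0\cap Z_1$, the coefficients at each regular height form a vector of $\mathcal V$ supported on kept zones, so they vanish. Thus $z$ restricts to zero, and the cycle space of $Q$ has dimension at most $ns$. ∎

Fix such a forest $F$. A vertex is *frozen* if it contains a cut, or an end of any of the following:

- an edge of a narrow band;
- a zone edge that is not regular;
- an edge of $Q$ that is not in $F$.

The number $f$ of frozen vertices satisfies
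$$f\le n+2ns+12n^2s+2ns\le15n^2s.\tag{4.3}$$

A *pump* is a nonnegative integer function on the vertices of $Q$ that vanishes at frozen vertices and has one of two properties:

- all its defects on $Q$ vanish; or
- its defects on $Q$ vanish except on two edges of one zone, where they are opposite, and it vanishes at the ends of all edges of that zone between these two.

The next lemma shows that the zones we discarded impose no further condition.

**Lemma 4.4.** If some pump is positive at a hot vertex, then $h$ pumps at $X$.

*Proof.* Regard the pump as a function $m$ on the gaps. It vanishes at the cuts. Its defects vanish on inner edges, on narrow bands, and on zone edges that are not regular.

Let $d_\zeta(k)$ be its defect in the zone $\zeta$ at the regular height $k$. The signed sum of the defects around any cycle is zero. By Fact 4.2(1), the vector $(d_\zeta(k))_\zeta$ therefore annihilates $\mathcal V$.

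Let $\zeta$ be a zone that is not kept. By maximality, $\mathcal V$ contains a vector with entry $1$ at $\zeta$ whose remaining support consists of kept zones. Since $\mathcal V$ splits over the clusters, we may take these zones in the cluster of $\zeta$. So $d_\zeta$ is a linear combination of the defect functions of the kept zones in its cluster.

If $m$ has no defects on $Q$, it thus has none on $G$, and Lemma 2.3 applies with any letter $c$.

Otherwise, let the two defects lie in the zone $\zeta_0$ at heights $k_1<k_2$, and let $c$ be the word between them. Every $d_\zeta$ is a multiple of $d_{\zeta_0}$, and is zero outside the cluster of $\zeta_0$. In each zone of that cluster, the word between $k_1$ and $k_2$ is $c$, by Fact 4.2(3).

For $k_1<k<k_2$, all defects at height $k$ vanish, so $m$ is constant on each cycle of Fact 4.2(1). These cycles connect the edges of height $k$ throughout the cluster. Since $m$ vanishes at the ends of that edge in $\zeta_0$, it vanishes at the ends of all of them.

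Finally, a band has at most one zone in the cluster. So Lemma 2.3 applies. ∎

### 4.4 Shifting subtrees

Consider the following intervals of gaps:

- the sources, and the targets, of the inner edges of each wide band;
- the sources, and the targets, of the regular edges of each kept zone;
- the interior of the fixed occurrence of $X$, and the interval of all gaps.

There are at most $7n$ of them. For an integer $\nu\ge1$, a class is *$\nu$-stable* if all its gaps are at distance more than $\nu$ from the endpoints of these intervals. At most $42n\nu$ classes fail to be $\nu$-stable.

**Lemma 4.5.** Let $H$ be a subtree of $Q$ whose vertices are $\nu$-stable.

1. For $0\le\delta<\nu$, adding $\delta$ to all gaps maps $H$ isomorphically onto a subtree $H+\delta$ of $Q$. Its vertices are $(\nu-\delta)$-stable, and hot vertices go to hot vertices.
2. Two distinct edges of $Q$ in one zone, each with an end in $H$, are more than $\nu/B$ apart.

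*Proof.* If $g$ lies in a $\nu$-stable class, then $g$ and $g+\delta$ belong to the same listed intervals. So translation gives a bijection between the inner edges at $g$ and those at $g+\delta$, and likewise for the edges of $Q$. Hence it takes a $\nu$-stable class onto a class, and (1) follows.

The two ends of each of these edges at $g$ are followed by the same $\nu$ letters. As $H$ is connected, the sources of the two edges in (2) are followed by the same $\nu$ letters. Apply Fact 2.2. ∎

## 5 Finding a pump

**Proposition 5.1.** Some pump is positive at a hot vertex.

We assume the contrary throughout Sections 5.1 and 5.2.

A component of $F$ without frozen vertices is a component of $Q$, and its indicator is a pump. So every component of $F$ with a hot vertex has a frozen vertex.

The *core* is the union of the frozen vertices and all paths of $F$ between them. In a component with a frozen vertex, the vertices outside the core form *pendant trees*, each joined to the core by one edge. An edge is *pendant* if it has an end in a pendant tree.

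The frozen vertices and the vertices of core degree at least three number at most $2f$. They divide the core into at most $2f$ paths, called *arcs*.

### 5.1 Pendant trees

Root each pendant tree at its vertex next to the core. For a pendant edge $e$, let $T(e)$ be the subtree below $e$. It has no frozen vertex, so $e$ is the only edge of $Q$ leaving it.

A vertex of a pendant tree is *critical* if it is hot, or if the subtrees of two of its children contain hot vertices.

**Lemma 5.2.** A downward path in a pendant tree has at most $2n$ critical vertices. A pendant tree has fewer than $D^{2n}$ hot vertices.

*Proof.* Let $e$ be the edge just above a critical vertex. We claim that $T(e)$ contains no edge from the zone of $e$.

Otherwise, let $e'$ be such an edge nearest to $e$ in that zone, and consider
$$m=\mathbf 1_{T(e)}\pm\mathbf 1_{T(e')}.$$
Since $T(e')\subset T(e)$, both signs give a nonnegative function. Its only nonzero defects are $\pm1$, on $e$ and $e'$, and one choice of sign makes them opposite. By the choice of $e'$, no edge between $e$ and $e'$ has an end in $T(e)$. So $m$ is a pump.

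This pump is positive on $T(e)\setminus T(e')$. That set contains a hot vertex, because the top vertex of $T(e)$ is critical. This contradiction proves the claim.

The edges above the critical vertices of a downward path therefore lie in distinct zones, which gives the first assertion. The critical vertices, ordered by ancestry, form a tree with at most $2n$ levels and at most $D$ children per vertex. This gives the second. ∎

### 5.2 Arcs

We first find an interval of a zone that contains no pendant edge.

**Lemma 5.3.** There is a set $I$ of $L$ consecutive edges of $Q$ in one zone such that:

1. every edge of $I$ that belongs to $F$ lies in the core;
2. from each end of each edge of $I$, a hot vertex can be reached in $Q$ without using any edge of $I$.

*Proof.* Call a core vertex *warm* if it is hot or carries a pendant tree with a hot vertex. By Lemma 5.2, one core vertex accounts for at most $D^{2n+1}$ hot vertices. So there are at least $\ell/K=400n^2\mu$ warm vertices.

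For each warm vertex choose a *tail*: a path, possibly trivial, that leads from it to a hot vertex along pendant edges. The tails are disjoint.

Remove from the core its frozen vertices and its vertices of core degree at least three. Also remove every core vertex that is not $\mu$-stable, or whose tail contains a vertex that is not. At most $2f+42n\mu\le43n\mu$ vertices are removed, and at most $43n\mu$ paths remain.

Since $43n\mu(4n+2)<400n^2\mu$, one of these paths has a subpath with exactly $4n+2$ warm vertices. Let $H$ be this subpath together with its tails. All vertices of $H$ are $\mu$-stable. Let $e$ be an edge of the subpath with $2n+1$ warm vertices on each side, and put
$$I=\{e+\delta:0\le\delta<L\}.$$

By Lemma 4.5(1), each $H+\delta$ is a subtree of $Q$ with hot vertices on both sides of $e+\delta$. Its vertices are $BL$-stable. By Lemma 4.5(2), it contains no other edge of $I$. This proves (2).

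Suppose $e+\delta$ lies in $F$. Its component in $F$ has a frozen vertex, since otherwise that component would be a component of $Q$ containing a hot vertex. So $e+\delta$ is a core edge or a pendant edge.

If it were pendant, $T(e+\delta)$ would contain one half of $H+\delta$. The copies of the first $2n$ warm vertices of that half would be critical, and so would the hot end of its last tail. These $2n+1$ vertices lie on one downward path, contrary to Lemma 5.2. This proves (1). ∎

Walk along an arc, and call the edges of $I$ that are met its *visits*. A visit is traversed either along or against its orientation.

**Lemma 5.4.** The visits of an arc are monotone in $I$.

*Proof.* Let $e$ and $e'$ be two visits traversed in the same direction. We claim that some visit made between them also lies between them in $I$.

Let $S$ consist of the vertices of the arc between $e$ and $e'$, together with their pendant trees. It has no frozen vertex. The only edges of $Q$ leaving it are $e$ and $e'$, and $\mathbf 1_S$ has opposite defects on them. By Lemma 5.3(2), $S$ contains a hot vertex, so $\mathbf 1_S$ is not a pump.

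Hence some edge lying between $e$ and $e'$ in $I$ has an end in $S$. This edge belongs to $F$ and is not pendant, by Lemma 5.3(1). So it is a visit made between $e$ and $e'$, which proves the claim.

It follows that consecutive visits have opposite directions. Of three consecutive visits,, the first and third therefore have the same direction, and the second must lie between them in $I$. ∎

*Proof of Proposition 5.1.* By Lemmas 4.3 and 5.3(1), at least $L-ns$ edges of $I$ lie on arcs. So there are at least $L-ns-2f$ pairs of consecutive visits.

By Lemma 5.4, each arc has at most $L/\delta_0=100nB$ such pairs at distance more than $\delta_0$.

If a pair is at distance at most $\delta_0$, then by Lemma 4.5(2) the part of the arc between its two edges has a vertex that is not $B\delta_0$-stable. These parts are disjoint. So there are at most $42nB\delta_0=0.42L$ pairs of this kind.

Together with (4.3), this gives
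$$0.58L\le ns+2f(100nB+1)\le3100\,n^3Bs .$$
But $L=10^4n^3Bs$, a contradiction. ∎

### 5.3 Proofs of the main results

*Proof of Theorem 1.2.* Choose $C$ so that $2^{Cn^4}\ge\Lambda^{3n^2+1}$ for all $n\ge2$. Replace $h$ by a shortest solution with the same values on $\mathcal S$, and suppose it pumps at no unknown of $\mathcal S$.

By Lemma 2.1, $W$ has no factor $u^B$, and (4.1) holds for some $X\in\mathcal S$. Proposition 5.1 and Lemma 4.4 then show that $h$ pumps at $X$, a contradiction. ∎

*Proof of Corollary 1.3.* Taking $\mathcal S$ to be the set of all unknowns gives the length bound. The algorithm is that of [PR98], recalled in Section 1.1.

For the count, it suffices to show that a solution is determined by the lengths of the values of the unknowns. Suppose two different solutions have the same lengths. Keep each letter on which they agree, and replace each letter on which they differ by $a^t$, for a fixed letter $a$. This gives a different solution for every $t$, contrary to finiteness. ∎

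*Proof of Corollary 1.4.* Part (1) and the length bound in (2) are the case $\mathcal S=\{X\}$.

Let $\mathcal L$ be finite, let $u=h(X)$, and let $v$ be a factor of $u$ of length $j\ge2$. Suppose no occurrence of $v$ in $W$ has a cut strictly inside it. Then the gaps that follow the first letters of these occurrences form a union of components of $G$ containing no cut. By Lemma 2.3, $h$ would pump at $X$.

So $u$ has at most $n(j-1)$ distinct factors of each length $j\geq 2$. A word $u$ with at most $\gamma j$ distinct factors of each length $j$ has a Lempel–Ziv parse with $O(\gamma\log|u|)$ phrases [RRRS13]. Hence it has a straight-line program of size $O(\gamma\log^2|u|)$ [Ryt03]. Here $\gamma=O(n)$ and $\log|u|=O(n^4)$. ∎

**Remark 5.5.** Two questions remain.

1. Our deformations only lengthen a solution. The full Plandowski–Rytter conjecture needs a way to shorten one, which this argument does not provide.
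2. We have not optimized the exponent $n^4$. The example in Section 1.1 shows that it cannot be made sublinear.

## Appendix A. Proof of Lemma 2.1

We follow the method of [Bul70, KP96]. Fix a primitive word $P$ of length $q$. A *run* in a word is a maximal interval of length at least $3q$ that reads a factor of a power of $P$. Distinct runs overlap in fewer than $q$ letters, so a letter lies in at most two runs. The *middle* of a run is obtained by removing $q$ letters from each end. Middles of distinct runs are disjoint.

*The linear system.* For each run $\pi$ of each $h(Y)$, put $x_\pi=\lfloor|\pi|/q\rfloor-3$.

Each run $R$ of $W$ gives a row of a matrix $A$. The row has a term $x_\pi$ for every occurrence of an unknown that meets $R$ in a run $\pi$. The sign is $+$ for occurrences in $U$ and $-$ for those in $V$. Put $b=Ax$.

Let $x'\ge0$ be an integer vector with $Ax'=b$. Change the length of the middle of each $\pi$ by $q(x'_\pi-x_\pi)$, keeping it periodic with the same first $q$ letters. The middle of each $R$ then changes in the same way on both sides of the equation. So $x'$ gives a solution.

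*The right-hand side.* Each symbol of $U$ or $V$ that meets $R$ contributes less than $4$ to $|R|/q$, beyond its term $x_\pi$ if it has one. If $R$ has no cut strictly inside it, then $b_R=0$. If it has $\kappa\ge1$ such cuts, then $|b_R|\le4(\kappa+1)\le8\kappa$. Hence $\|b\|_1\le16n$.

*The minors.* Call a row *simple* if it has at most one term of each sign. When a row has two or more terms of one sign, each of these comes from a run that is a prefix or a suffix of its occurrence. There are at most $2n$ such terms, lying in at most $n$ rows. So the other rows, those that are not simple, have at most $3n$ terms in total.

A matrix whose rows have at most one $+1$ and at most one $-1$, and no other nonzero entry, is totally unimodular. Expanding the rows that are not simple into their terms shows that all minors of $A$ are at most $\Delta=2^{3n}$ in absolute value.

*The bound.* By Cramer's rule and Carathéodory's theorem,
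$$x=x^0+\sum_i\alpha_ir_i,\qquad \alpha_i\geq 0 .$$
Here $x^0$ is a convex combination of vertices of $\{x'\ge0:Ax'=b\}$, so its entries are at most $16n\Delta$. The $r_i$ are linearly independent integer vectors on extreme rays of $\{r\ge0:Ar=0\}$, with entries at most $\Delta$.

If some $r_i$ were nonzero on a run of an unknown in $\mathcal S$, the vectors $x+tr_i$ would show that $h$ pumps there, with $c=P$. So all $r_i$ vanish on these runs. It follows that every $\alpha_i<1$, since otherwise $x-r_i$ would give a shorter solution with the same values on $\mathcal S$.

At most $3n$ of the $r_i$ are nonzero at any one coordinate. To see this, group the coordinates into blocks connected by simple rows. Vectors in $\ker A$ are constant on blocks. If a block occurs only in simple rows, an extreme ray that is nonzero on it is spanned by its indicator. All remaining extreme rays are supported on the at most $3n$ blocks that occur in other rows, so they span a space of dimension at most $3n$.

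Therefore $x_\pi\le19n\Delta$ for all $\pi$, and every run $R$ of $W$ satisfies
$$|R|/q\le n(19n\Delta+4)<2^{8n}=B .$$
As $P$ was arbitrary, $W$ has no factor $u^B$. ∎
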